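\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\Per}{{\rm Per}}
\newcommand{\graph}{{\rm graph}}
\newcommand{\head}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title{Smooth billiards with infinite topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Billiards, topological entropy, homoclinic tangencies, measures of maximal entropy.}

\begin{abstract}
We construct an open set of planar tables with $C^\infty$ boundary in which the generic billiard map and flow have infinite topological entropy. This set contains simply connected tables, and tables arbitrarily close to an ellipse with one small convex obstacle. For these billiards no measure of maximal entropy is adapted. We also construct, in each finite class of smoothness, strictly convex tables with any prescribed positive entropy and no measure of maximal entropy. This answers a question of Lima and Matheus in the negative.
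\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Q\subset\R^2$ be a compact connected domain with smooth boundary. A particle moves in $Q$ along straight lines and is reflected at the wall $\partial Q$. The {\em billiard map} $f$ acts on the space of collisions $M=\partial Q\times[-\frac\pi2,\frac\pi2]$. If the wall is a $C^\infty$ convex curve of positive curvature, then $f$ is a smooth diffeomorphism of an annulus. Its topological entropy is finite, and some invariant measure attains it \cite{New89}. If $Q$ is not convex, some trajectories graze the wall. Then $f$ is discontinuous along a set $\mathscr D$, near which $df$ is unbounded.

\medskip
In the classes of non-convex tables where entropy is understood, these singularities do not change the picture. Non-degenerate semi-dispersing billiard flows have finite topological entropy \cite{BFK}, and finite horizon dispersing billiards have a unique measure of maximal entropy \cite{BD,CD}. Lima and Matheus \cite{LM} built symbolic models for the hyperbolic measures of a billiard that are {\em adapted}, i.e.\ satisfy $\int\log d(x,\mathscr D)\,d\mu>-\infty$. They asked whether every billiard map of positive topological entropy has a measure of maximal entropy, and whether this measure is adapted and Bernoulli.

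We show that for general smooth tables even finiteness of the entropy fails, and that it fails generically in an open set. Let $\mathscr B$ be the space of tables with $C^\infty$ boundary, with the $C^\infty$ topology.

\begin{theorem}\label{Thm-billiard}
There is an open set $\mathscr U\subset\mathscr B$ such that, for every $Q$ in a residual subset of $\mathscr U$, the billiard map and the billiard flow have infinite topological entropy. Moreover:
\begin{enumerate}[$(1)$]
\item $\mathscr U$ contains simply connected tables.
\item Let $E$ be a non-circular ellipse, and fix an interior point off its major axis. If $O$ is a small enough obstacle of positive curvature around this point, then $E\setminus O$ belongs to the closure of $\mathscr U$.
\end{enumerate}
\end{theorem}

The tables near $E\setminus O$ have no corners, no flat points and bounded free flights. The entropy is carried by compact invariant sets disjoint from $\mathscr D$, so the conclusion does not depend on how entropy is defined for discontinuous maps.

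\begin{corollary}\label{Cor}
For every table in this residual set:
\begin{enumerate}[$(1)$]
\item $f$ has measures of maximal entropy, some of them not ergodic, and none of them is adapted.
\item $\limsup_{n\to\infty}\frac1n\log\#\{x:f^n(x)=x\}=\infty$.
\end{enumerate}
\end{corollary}

One of our perturbation lemmas also shows that a finite entropy need not be attained. The tables in \cite{LM} have $C^3$ walls, so the next result settles the first part of their question. By Newhouse's theorem it is false for $r=\infty$.

\begin{theorem}\label{Thm-no-MME}
For every integer $r\geq3$ and every $H>0$, there is a convex table with $C^r$ boundary of positive curvature whose billiard map has topological entropy $H$ and no measure of maximal entropy.
\end{theorem}

Theorem \ref{Thm-billiard} follows from a general criterion, Theorem \ref{Thm-main}, which needs some definitions. We describe a collision by the arclength $s$ of its {\em base point} and by the component $p$ of the velocity along the wall.

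\head{Set of discontinuities $\mathscr D$} It consists of the $x\in M$ whose trajectory is tangent to the wall at $x$, or at its next or previous contact with the wall. An orbit that avoids $\mathscr D$ is {\em regular}. We let $\htop(Q)$ be the supremum of the entropies of the invariant probability measures with $\mu(\mathscr D)=0$.

\head{Saddle} It is a regular hyperbolic periodic orbit $P$. We write $\chi(P)$ for its positive Lyapunov exponent per collision.

\head{Private tangency} Let $z$ be a point of a regular orbit homoclinic to a saddle $P$. Assume that no other point of this orbit, and no point of $P$, has the same base point as $z$. Assume also that the branches of $W^u(P)$ and $W^s(P)$ through $z$ are graphs $p=\gamma^u(s)$ and $p=\gamma^s(s)$, and put $g=\gamma^u-\gamma^s$. We call $z$ a {\em private tangency of order $\geq n$} if $g$ and its first $n\geq1$ derivatives vanish at $z$. It is {\em quadratic} if $g''\neq0$ at $z$, and {\em flat} if $g\equiv0$ near $z$.

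\head{Grazing connection} It is a trajectory $\mathcal O$, asymptotic to a saddle $P_0$ in both time directions, with the following properties.
\begin{enumerate}
\item[(GC1)] $\mathcal O$ is tangent to the wall exactly once, at a point $c_*$ of non-zero curvature, and $c_*$ is not a collision point of $\mathcal O$ or $P_0$.
\item[(GC2)] If the wall near $c_*$ is ignored, then $\mathcal O$ contains a flat private tangency.
\item[(GC3)] The common arc of $W^u(P_0)$ and $W^s(P_0)$, carried to the tangent flight, is transverse to the curve of lines tangent to the wall near $c_*$.
\end{enumerate}

\head{$H$--horseshoe} It is a compact $f^n$--invariant set of regular points on which $f^n$ is semiconjugate to the full shift on $N>e^{Hn}$ symbols, in such a way that each periodic sequence lifts to a point of the same period.

\begin{theorem}\label{Thm-main}
Let $Q_0\in\mathscr B$ have a grazing connection. Every neighborhood of $Q_0$ contains a non-empty open set $\mathscr U$ with the following property: for each $H>0$, the tables that have an $H$--horseshoe contain an open and dense subset of $\mathscr U$.
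\end{theorem}

\subsection{Related literature}
We discuss the closest results and the origin of the tools.

\head{Maximal measures for billiards} Baladi and Demers \cite{BD} constructed an adapted Bernoulli measure of maximal entropy for finite horizon dispersing billiards under a sparse recurrence condition. Climenhaga and Day \cite{CD} proved existence and uniqueness without that condition. Dispersing billiards can carry non-adapted measures \cite{CDLZ}.

\head{Infinite entropy} The map of a Lorentz gas with infinite horizon has infinite topological entropy \cite{Che}. So do certain return maps, with unbounded return times, of billiards in circular polygons \cite{CR}. We know of no earlier example for the billiard map of a bounded table with smooth boundary.

\head{Homoclinic tangencies} Creating entropy by wiggling an arc of tangencies goes back to Misiurewicz \cite{Mis} and Newhouse \cite{New78}. Downarowicz and Newhouse \cite{DN} and Buzzi \cite{Buz} used the fact that the gain in the $C^r$ topology is $\chi/r$. The examples of \cite{Mis,Buz} are $C^r$ diffeomorphisms with no measure of maximal entropy. Persistent tangencies are due to Newhouse \cite{New79}, and to Duarte \cite{Dua} in the conservative case. Gonchenko, Turaev and Shilnikov \cite{GTS} showed how to raise the order of a tangency, and Callis \cite{Cal} did this for convex billiards; his injectivity condition is close to our notion of privateness. Section \ref{Sec-tangencies} gives direct proofs of the billiard versions that we need. The use of compositions of H\'enon-like maps in Section \ref{Sec-configuration} comes from Turaev \cite{Tur}.

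\head{Grazing orbits} The square root singularity at a grazing collision is classical \cite{Nor,CM}. Turaev and Rom-Kedar \cite{TR} used grazing periodic and homoclinic orbits to create elliptic islands in smooth approximations of billiards.

\medskip
Our results leave the following problems open.

\head{Question} Is infinite entropy generic among all non-convex smooth tables? Can a $C^\infty$ table of finite entropy have no measure of maximal entropy, or a non-adapted one?

\subsection{Methodology}
Every $C^\infty$ neighborhood contains a $C^r$ ball for some $r$. We fix $r$ and $H$, and prove Theorem \ref{Thm-main} in four steps.
\begin{enumerate}[(1)]
\item Near $Q_0$ we build a thick horseshoe which persistently has both homoclinic tangencies and grazing homoclinic orbits. This defines $\mathscr U$, which does not depend on $r$ or $H$.
\item In any table of $\mathscr U$, we turn a grazing orbit into a saddle $P$ of fixed period that hits the wall at an arbitrarily small angle. In this way $\chi(P)>(r+1)H$.
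\item We use the persistent tangencies to give $P$ a tangency of order $\geq r$, and we make it flat.
\item A $C^r$--small wiggle of the wall creates an $H$--horseshoe.
\end{enumerate}
For diffeomorphisms the exponents are locally bounded, so the gain in step (4) tends to zero as $r\to\infty$, in agreement with Yomdin's theorem \cite{Yom}. The new point is that grazing allows us to choose the exponent after $r$, densely in an open set of tables.

\subsection{Preliminaries}
The space $\mathscr B$ is locally an open subset of a Fr\'echet space, so it is a Baire space. A {\em small perturbation} is $C^\infty$--small unless we say otherwise. We write $\|\cdot\|_j$ for the $C^j$ norm. The map $f$ preserves $ds\wedge dp$, and along a regular orbit segment it depends smoothly on the table. We use three standard facts.

\head{(F1) Normal form} Near a saddle fixed point with multipliers $\lambda>1>\lambda^{-1}$, a $C^\infty$ area preserving map is conjugate, by a $C^\infty$ area preserving change of coordinates, to $(x,y)\mapsto(xe^{\phi(xy)},ye^{-\phi(xy)})$ with $\phi(0)=\log\lambda$ \cite{Ste,BLW}.

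\head{(F2) Horseshoes} The stable and unstable laminations of a hyperbolic horseshoe of a $C^3$ surface diffeomorphism extend to foliations with $C^1$ holonomies and $C^1$ tangent fields. These foliations, and the thickness of the Cantor sets that the laminations cut out on a transversal, vary continuously with the map \cite[Chapter 4 and Appendix 1]{PT}.

\head{(F3) Thick intersections} Two Cantor sets in $\R$ are {\em interleaved} if each meets the interior of the convex hull of the other. If they are interleaved and both have thickness greater than $1+\sqrt2$, their intersection contains a Cantor set. This is due to Williams; see \cite{HKY}.

\section{Perturbations of the wall}\label{Sec-wall}

\subsection{Prescribing the reflection of a front}
Fix a regular collision and a small compact arc $I$ around its base point. We label a line close to the incoming ray, or to the outgoing ray, by the pair $(s,p)$ with which it crosses $I$. When the wall is moved inside $I$, we keep these labels, which refer to the unperturbed arc. Reflection in the new wall is then a local diffeomorphism $K$ from incoming labels to outgoing labels. For the unperturbed wall $K={\rm Id}$.

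\begin{lemma}[Mirror lemma]\label{Lemma-mirror}
Let $\gamma:I\to(-1,1)$ be smooth. Each smooth function $G$ supported in the interior of $I$, with $\|G\|_3$ small, determines a table $Q^G$, which depends continuously on $G$ and differs from $Q$ only over ${\rm supp}\,G$, such that:
\begin{enumerate}[$(1)$]
\item $K(\graph\,\gamma)=\graph(\gamma+G')$.
\item For $j\geq1$ and $\|G\|_{j+2}$ small, the $C^{j+1}$ distance between the two walls and the norm $\|K-{\rm Id}\|_j$ near $\graph\,\gamma$ are $O(\|G\|_{j+2})$.
\end{enumerate}
The constants are uniform for $\gamma$ in a $C^\infty$--compact set. By time reversal, the lemma also holds with $K^{-1}$ in place of $K$.
\end{lemma}

\begin{proof}
Let $c(s)$ parametrize $I$, and let $\Gamma'=\gamma$. The incoming lines with labels $(s,\gamma(s))$ foliate a neighborhood of $I$. Their unit direction field $v^-$ is the gradient of the function $u$ that equals $\Gamma(s)$ at $c(s)$ and grows with unit speed along each line. Let $v^+(s)$ be the direction of the outgoing line with label $(s,\gamma(s)+G'(s))$. We solve
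\begin{equation}\label{eq-mirror}
u\big(c(s)+tv^+(s)\big)=\Gamma(s)+G(s)+t
\end{equation}
for $t$. Since $v^-\cdot v^+\neq1$, the implicit function theorem gives $t=T(s,G(s),G'(s))$ with $T$ smooth and $T(s,0,\cdot)=0$.

The new wall is $\tilde c=c+tv^+$. Differentiating \eqref{eq-mirror} and using $|v^+|=1$, we get
$$
v^-\cdot\tilde c\,'=\gamma+G'+t'=v^+\cdot\tilde c\,'.
$$
This is the law of reflection, and it proves (1). The difference $\tilde c-c$ is a smooth function of $(s,G,G')$ that vanishes where $G=0$. The map $K$ is obtained from $\tilde c$ and $\tilde c\,'$ by the implicit function theorem. This proves (2).
\end{proof}

Let $z$ be a private tangency. The base points of its orbit accumulate only on those of $P$. Hence, if $I$ is small, a trajectory that follows this orbit closely stays away from $I$ except at the collision near $z$. The mirror lemma with $\gamma=\gamma^u$ therefore preserves $P$ and the outgoing branch of $W^s(P)$, and it replaces $g$ by $g+G'$.

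\subsection{Passages near a saddle}
Let $P$ be a saddle. Fix a period $m$ for which its multipliers are positive, and put $\lambda=e^{m\chi(P)}$. Let $z_1\in W^s(P)$ and $z_2\in W^u(P)$ be regular collisions outside $P$, near which these manifolds are the graphs of $\gamma_1$ and $\gamma_2$.

\begin{lemma}[Passage lemma]\label{Lemma-passage}
There are an integer $n_0$, arcs $I_1,I_2$ around the base points of $z_1,z_2$, and smooth functions $\alpha$ on $I_1$ and $\beta$ on $I_2$ with non-vanishing derivatives, such that the following holds. For $k$ large and $(s_1,s_2)\in I_1\times I_2$, there is a regular orbit segment of $n_0+km$ flights from
$$
\big(s_1,\gamma_1(s_1)+\lambda^{-k}A_k(s_1,s_2)\big)\quad\text{to}\quad\big(s_2,\gamma_2(s_2)+\lambda^{-k}B_k(s_1,s_2)\big).
$$
As $k\to\infty$, in the $C^\infty$ topology,
$$
A_k\to A:=-\alpha'(s_1)\beta(s_2),\qquad B_k\to B:=\alpha(s_1)\beta'(s_2).
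$$
If the arcs are small and $k$ is large, the segment follows the future of $z_1$ and then the past of $z_2$ as closely as we wish.
\end{lemma}

\begin{proof}
Take the coordinates (F1) for $f^m$ at a point of $P$. Carry them by fixed iterates of $f$ to coordinates $(x_1,y_1)$ near $z_1$ and $(x_2,y_2)$ near $z_2$. Put $q_i=p-\gamma_i(s)$. Since $dx_i\wedge dy_i=ds\wedge dq_i$, there are functions $\alpha,\beta$ with $\alpha',\beta'\neq0$ such that
\begin{align*}
x_1&=-q_1/\alpha'(s)+O(q_1^2),& y_1&=\alpha(s)+O(q_1),\\
x_2&=\beta(s)+O(q_2),& y_2&=q_2/\beta'(s)+O(q_2^2).
\end{align*}
The normal form preserves $xy$. So its $k$-th iterate sends $(x_1,y_1)$ to $(x_2,y_2)$ exactly when $x_1=\lambda^{-k}x_2\Theta$ and $y_2=\lambda^{-k}y_1\Theta$, where
$$
\Theta=\exp\big(-k[\phi(\lambda^{-k}x_2y_1\Theta)-\phi(0)]\big).
$$
As $k\lambda^{-k}\to0$, this equation has a solution $\Theta_k(x_2,y_1)$ that tends to $1$ in $C^\infty$. Substitute $q_1=\lambda^{-k}A_k$ and $q_2=\lambda^{-k}B_k$. The resulting equations converge in $C^\infty$ to $-A_k/\alpha'=\beta$ and $B_k/\beta'=\alpha$, and the implicit function theorem solves them. The last assertion is clear in the normal form.
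\end{proof}

\subsection{The return equation}
Let $z$ be a flat private tangency, with $\gamma^u=\gamma^s=\gamma$. Apply the passage lemma with $z_1=z_2=z$, and fix a smaller arc $I$ around the base point of $z$.

\begin{lemma}\label{Lemma-return}
Let $k$ be large, and let $G$ be supported in $I$ with $\|G\|_3$ small. For each $(s,s')\in I\times I$, the table $Q^G$ has a regular segment of $n_0+km$ flights between the outgoing lines with labels
$$
\big(s,\gamma(s)+\lambda^{-k}\widetilde A(s,s')\big)\quad\text{and}\quad\big(s',\gamma(s')+G'(s')+\lambda^{-k}\widetilde B(s,s')\big).
$$
We have $\partial_{s'}\widetilde A\neq0$. If $k\to\infty$ and $\|G\|_{j+3}\to0$, then $\widetilde A\to A$ and $\widetilde B\to B$ in $C^j$.
\end{lemma}

\begin{proof}
Write $(\bar s,\bar p)=K(s,p)$. The function $\bar p-\gamma(\bar s)-G'(\bar s)$ vanishes on $\graph\,\gamma$ and is $C^{j+1}$--close to $p-\gamma(s)$. So it equals $(p-\gamma(s))(1+e)$ with $\|e\|_j$ small.

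Given $(s,s')$, there is a unique $\sigma$ near $s'$ such that $K$ sends the end of the passage indexed by $(s,\sigma)$ to a label with first coordinate $s'$. The function $\sigma$ is $C^{j+1}$--close to $s'$. Take $\widetilde A=A_k(s,\sigma)$ and $\widetilde B=(1+e)B_k(s,\sigma)$. Then $\partial_{s'}\widetilde A$ is close to $-\alpha'\beta'\neq0$.
\end{proof}

Consequently, the segments indexed by $(s_i,s_{i+1})$ join into an orbit of $Q^G$ if and only if, for all $i$,
\begin{equation}\label{eq-return}
\lambda^kG'(s_i)=\widetilde A(s_i,s_{i+1})-\widetilde B(s_{i-1},s_i).
\end{equation}

\section{Homoclinic tangencies}\label{Sec-tangencies}

\subsection{From flat tangencies to entropy}

\begin{lemma}\label{Lemma-snake}
Let $z$ be a flat private tangency of $P$. Let $r\geq2$ and $0<H<\chi(P)/(r+1)$. There is $G$, supported in an arbitrarily small arc around the base point of $z$ and with $\|G\|_{r+1}$ arbitrarily small, such that $Q^G$ and all tables close to it have an $H$--horseshoe.
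\end{lemma}

\begin{proof}
Fix $C>\|A\|_0+\|B\|_0+1$, and a bump function $\psi$ supported in the given arc and equal to $1$ on a subarc $I'$. Put
$$
\omega=\lambda^{k/(r+1)},\qquad G(s)=2C\lambda^{-k}\omega^{-1}\psi(s)\sin(\omega s).
$$
Then $\|G\|_{r+1}=O(\lambda^{-k}\omega^r)=O(\omega^{-1})$, which tends to zero. So for large $k$ the right side of \eqref{eq-return} is smaller than $C$ in absolute value. On $I'$ the left side is $2C\cos(\omega s_i)$. There are $N\geq c\,\omega$ disjoint closed intervals in $I'$, with $c>0$ independent of $k$, on each of which it goes from $2C$ to $-2C$.

Prescribe a periodic sequence of these intervals. When $s_i$ is at either end of its interval, the difference of the two sides of \eqref{eq-return} has a definite sign, whatever the values of $s_{i\pm1}$. The signs at the two ends are opposite. By the Poincar\'e--Miranda theorem, there is a solution with the same period and with each $s_i$ in the prescribed interval.

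The solutions with all terms in the chosen intervals form a compact set. Their itineraries include all periodic sequences, hence all sequences. This is an $H$--horseshoe for large $k$, because
$$
\liminf_{k\to\infty}\frac{\log N}{n_0+km}\geq\frac{\chi(P)}{r+1}>H.
$$

Now fix $k$. Since $\partial_{s'}\widetilde A\neq0$, the segments of Lemma \ref{Lemma-return} are non-degenerate solutions of a boundary value problem with data $(s,s')$ in a compact set. So they persist in nearby tables, and their end labels vary continuously. The sign conditions are strict, so they persist too.
\end{proof}

\subsection{Raising the order of a tangency}

\begin{lemma}\label{Lemma-merge}
Let $z_1$ be a private tangency of order $\geq n$, and $z_2$ a quadratic private tangency of the same saddle. Assume that neither orbit passes through the base point of the other tangency. Then an arbitrarily small perturbation, supported in arbitrarily small arcs $I_1,I_2$ around the two base points, creates a private tangency of order $\geq n+1$ with base point in $I_1$.
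\end{lemma}

\begin{proof}
Put both base points at $s=0$, and write $g_i=\gamma_i^u-\gamma_i^s$. We may assume that $g_1^{(n+1)}(0)\neq0$. We will bring a sharp fold of $W^s(P)$ close to $z_1$, and use it to cancel this derivative.

Apply the passage lemma to $\gamma_1^s$ and $\gamma_2^u$, and put $\ve=\lambda^{-k}$. At $z_2$ apply the reversed mirror lemma to $\gamma_2^s$ with $G=\mu G_0$, where $G_0$ is fixed and $G_0'=1$ near $0$. Near $s=0$, the incoming lines on $\graph(\gamma_2^s+\mu)$ are then reflected into $W^s(P)$. Hence the passage indexed by $(s_1,s_2)$ lies in $W^s(P)$ if
\begin{equation}\label{eq-fold}
g_2(s_2)+\ve B_k(s_1,s_2)=\mu.
\end{equation}

By the Morse lemma with parameters, the left side equals $c_k(s_1)\pm u^2$. Here $u=u_k(s_1,s_2)$ converges in $C^\infty$ to a local coordinate in $s_2$, and $c_k/\ve\to\alpha(s_1)\beta'(0)$ in $C^\infty$. In particular $c_k'/\ve$ is bounded away from zero. So there is a sign $\kappa$ such that, for small $d>0$ and $\mu=c_k(-\kappa d)$, equation \eqref{eq-fold} has two solutions near $s_1=0$:
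$$
u(s_1)=\pm\ve^{1/2}(d+\kappa s_1)^{1/2}q(s_1).
$$
The function $q$ is positive, bounded away from zero and bounded in every $C^j$, uniformly in $k$ and $d$. Note that $\mu=O(\ve)$.

Each solution gives a branch $\graph(\gamma_1^s+w)$ of $W^s(P)$ outgoing from $I_1$. Here $w(s)=\ve\widehat A_k(s,u(s))$, where $\widehat A_k$ is $A_k$ written in the variables $(s_1,u)$. The functions $\widehat A_k$ converge in $C^\infty$, and the limit has non-zero $u$--derivative because $\alpha'\beta'\neq0$.

We have $u^{(i)}(0)=O(\ve^{1/2}d^{1/2-i})$. In the chain rule for $w^{(j)}(0)$, the term with no derivative of $u$ is $O(\ve)$. The term $\ve\,\partial_u\widehat A_k\,u^{(j)}$ dominates all the remaining ones, which are smaller by a factor $O(d)$ or $O((\ve d)^{1/2})$. Thus, for $j\geq1$ and $\ve,d\to0$,
$$
w^{(j)}(0)=\pm\ve^{3/2}d^{1/2-j}\big(C_j+o(1)\big)+O(\ve),\qquad C_j\neq0.
$$

Take $d=t\ve^{3/(2n+1)}$. Then $w^{(n+1)}(0)\to\pm C_{n+1}t^{-n-1/2}$, uniformly for $t$ in compact subsets of $(0,\infty)$. Choose the sign suitably. By the intermediate value theorem, for each large $k$ there is $t$, bounded away from $0$ and $\infty$, with $w^{(n+1)}(0)=g_1^{(n+1)}(0)$. For $0\leq j\leq n$ we then have $w^{(j)}(0)=O(d)+O(\ve)\to0$.

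Finally, apply the mirror lemma to $\gamma_1^u$. Take $G$ to be a fixed cutoff times a primitive of the Taylor polynomial of $w$ of degree $n$ at $0$. Then $G\to0$ in $C^\infty$ as $k\to\infty$. The difference between the two outgoing branches is $g_1+G'-w$, and it vanishes at $0$ together with its first $n+1$ derivatives.

The new homoclinic orbit hits $I_1$ once and $I_2$ once. Since $w'(0)\to0$, its tangent direction at $I_1$ is close to the original one, so both branches are graphs over the new wall. Hence the tangency is private.
\end{proof}

\section{A persistent configuration}\label{Sec-configuration}

\subsection{The model}
Let $\nu=0.49$, $u_1=0.495$, $u_2=0.505$ and $\delta=10^{-3}$. We define a map $\Phi$ on a union $D$ of six compact pieces.

\head{The horseshoe} Let $D_0$ and $D_1$ be the closed $\delta$--neighborhoods of $[0,\nu]\times[0,1]$ and $[1-\nu,1]\times[0,1]$. Put
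$$
\Phi(x,y)=\big(\tfrac x\nu,\nu y\big)\ \text{ on }D_0,\qquad\Phi(x,y)=\big(\tfrac{1-x}\nu,1-\nu y\big)\ \text{ on }D_1.
$$
The maximal invariant set in $D_0\cup D_1$ is $\Lambda=\mathcal C\times\mathcal C$, where $\mathcal C$ is a Cantor set of thickness $\nu/(1-2\nu)=24.5$. Its {\em unstable leaves} are the segments $[0,1]\times\{t\}$, and its {\em stable leaves} are the segments $\{t\}\times[0,1]$, with $t\in\mathcal C$. The first branch preserves the horizontal orientation and the second reverses it.

\head{The folding excursion} Let $D_2$ be the square with center $(u_1,0)$ and side $2\delta$. On $D_2$, let $\Phi$ be the rigid motion that turns by $45^\circ$ and sends the center to $(-1,-1)$. Put $D_3=\Phi(D_2)$, and define $\Phi$ on $D_3$ by requiring that
$$
\Phi^2(x,y)=\big(y+(x-u_1)^2,\,2u_1-x\big)\quad\text{on }D_2.
$$

\head{The grazing excursion} Let $D_4$ be the square with center $(u_2,0)$ and side $2\delta$. On $D_4$, let $\Phi$ be the translation that sends the center to $(2,2)$. Put $D_5=\Phi(D_4)$, and define $\Phi$ on $D_5$ by requiring that
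$$
\Phi^2(x,y)=\big(y+x-u_2,\,2u_2-x\big)\quad\text{on }D_4.
$$

\medskip
The six pieces have disjoint projections to the $x$--axis, and their images have disjoint projections to the $y$--axis. For a smooth $U:\R\to\R$, let $T_U(x,y)=(U(x)-y,x)$.

\begin{lemma}\label{Lemma-Henon}
There are $U$, an integer $\ell$ and a constant $C$ such that
$$
T_U^\ell(x,y+C)=\Phi(x,y)+(0,C)\quad\text{on }D,
$$
and the intermediate iterates have first coordinate smaller than $-10$.
\end{lemma}

\begin{proof}
The map $T_0$ is a rotation of order four, and $T_0^3T_U(x,y)=(x,y-U(x))$. So all vertical and horizontal shears are compositions of maps of the form $T_U$, and therefore so are all area preserving affine maps. Hence $\Phi=T_{U_{i,\ell}}\circ\cdots\circ T_{U_{i,1}}$ on $D_i$. Inserting copies of $T_0^4$, we may take the same $\ell\geq4$ for all $i$.

This composition sends $(t_1,t_0)$ to $(t_{\ell+1},t_\ell)$, where $t_{n+1}+t_{n-1}=U_{i,n}(t_n)$. Put $C_{i,1}=C_{i,\ell+1}=0$ and $C_{i,0}=C_{i,\ell}=C$. Choose $C$ and the remaining constants $C_{i,n}$ very negative and far from each other.

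For $0\leq i\leq5$ and $1\leq n\leq\ell$, consider the range of $C_{i,n}+t_n$ over $D_i$. These compact sets are pairwise disjoint. For $n=1$ and $n=\ell$ this follows from the disjointness of the projections, and in the other cases from the choice of constants. So there is a smooth $U$ such that, near each of these sets,
$$
U(C_{i,n}+t)=C_{i,n+1}+C_{i,n-1}+U_{i,n}(t).
$$
Then $X_n=C_{i,n}+t_n$ satisfies $X_{n+1}+X_{n-1}=U(X_n)$, as required.
\end{proof}

\subsection{Realization by billiards}
Let $Q_0$ have a grazing connection, with flat private tangency $z$ at $s=0$. After reversing time if necessary, the contact at $c_*$ comes after $z$. Fix a small arc $I_*$ around $c_*$.

\head{Virtual trajectories} These are the trajectories for which $I_*$ is transparent. The lemmas of Section \ref{Sec-wall} apply to the virtual trajectories near the grazing connection.

\head{Depth} The {\em depth} $\xi$ of a line close to the tangent flight is its signed distance to the parallel tangent of $I_*$. It is positive if the line crosses the wall. A virtual trajectory is a true one as long as these flights have negative depth.

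\medskip
An outgoing line near $z$ determines the next flight near $c_*$, so $\xi$ is a smooth function of its label. By (GC3), the function $s\mapsto\xi(s,\gamma(s))$ has a simple zero at $0$.

\begin{proposition}\label{Prop-realization}
Every neighborhood of $Q_0$ contains a non-empty open set $\mathscr U$ for which there are an arc $J$ of the wall and a chart $(x,y)$ on a set of outgoing lines with the following properties. For $Q\in\mathscr U$:
\begin{enumerate}[$(1)$]
\item A fixed iterate of the virtual billiard map defines a map $\Phi_Q:D\to\R^2$, as $C^3$--close to $\Phi$ as we wish.
\item A trajectory given by an orbit of $\Phi_Q$ in $D$ hits $J$ at each visit to $D_3$, and stays away from $J$ otherwise. On $D_3$, an affine function of the base point is $C^1$--close to $x$.
\item Such a trajectory can meet $I_*$ only in the first flight near $c_*$ after a visit to $D_5$. On $D_5$, a positive multiple of the depth of this flight is $C^1$--close to $x-2$.
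\end{enumerate}
\end{proposition}

\begin{proof}
Put $s=\rho(X-2)$. Here $\rho$ is small, and its sign is chosen so that the depth increases with $X$. The variable $X$ ranges over a fixed compact interval, large enough for Lemma \ref{Lemma-Henon}. With $\kappa=\alpha'(0)\beta'(0)\neq0$, Taylor's formula gives
$$
A(s_i,s_{i+1})-B(s_{i-1},s_i)=c_0+c_1\rho X_i-\kappa\rho(X_{i+1}+X_{i-1})+O(\rho^2).
$$
The numbers $c_0,c_1$ do not depend on the $X$'s, and the error is $O(\rho^2)$ in every $C^j$ norm.

Choose $V$, supported in $I$, with $V'(s)=c_0+c_1\rho X-\kappa\rho U(X)$ on this range. Take $G=\lambda^{-k}V$, which tends to $0$ in $C^\infty$ as $k\to\infty$. After division by $\kappa\rho$, equation \eqref{eq-return} becomes
$$
X_{i+1}+X_{i-1}=U(X_i)+\text{error}.
$$
The error is as small as we wish in any given $C^j$ norm, if we take first $\rho$ small and then $k$ large.

Since $\partial_s\widetilde B\neq0$, the pair $(X_i,X_{i-1})$ is a chart for the outgoing line
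$$
\big(s_i,\gamma(s_i)+G'(s_i)+\lambda^{-k}\widetilde B(s_{i-1},s_i)\big).
$$
In this chart the virtual return map is close to $T_U$. With $(x,y)=(X_i,X_{i-1}-C)$, Lemma \ref{Lemma-Henon} gives (1) for $Q_0^G$.

As $k\to\infty$, the label above converges in $C^\infty$ to $(s_i,\gamma(s_i))$. So the base point on the new wall converges to $\rho(X_i-2)$, and the depth converges to $c\rho(X_i-2)+O(\rho^2)$ with $c\rho>0$. Let $J$ be the open arc $-\frac32<X<-\frac12$. Among the visits to $I$ made by the trajectories that define $\Phi_Q$, only those in $D_3$ have $X$ near $J$, and only those in $D_5$ have $X>\frac32$. Between visits to $I$, the trajectories stay away from $I$ and pass near $I_*$ only once. This gives (2) and (3) for $Q_0^G$.

Keep the chart fixed. All three properties then hold in a neighborhood $\mathscr U$ of $Q_0^G$.
\end{proof}

For $Q\in\mathscr U$ we keep the names $\Lambda$, stable leaf and unstable leaf for the continuations of these objects. They consist of true regular trajectories in the relevant time direction. We push the unstable leaves into $D_3$ and $D_5$ by $\Phi_Q$, and we pull the stable leaves back to $D_3$ and $D_5$. Let $S\subset D_5$ be the curve of depth zero.

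\begin{lemma}\label{Lemma-thick}
If $\Phi_Q$ and the functions in Proposition \ref{Prop-realization} are close enough to the model, then for every $Q\in\mathscr U$:
\begin{enumerate}[$(1)$]
\item There are infinitely many points of $D_3$, with distinct base points, at which an unstable leaf has a quadratic tangency with a stable leaf. Near these points both leaves are graphs over the wall.
\item There are uncountably many points of $S$ at which an unstable leaf meets a stable leaf. At these points the two leaves and $S$ are pairwise transverse.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first the model. Seen in $D_2$, the two families of leaves are $y=t$ and $y=t-(x-u_1)^2$, with $t\in\mathcal C$. They are quadratically tangent along the line $x=u_1$. After the rotation into $D_3$, this line and the common tangents have slopes $\pm1$. Seen in $D_4$, the families are $y=t$ and $y=t-(x-u_2)$, and $S$ is the line $x=u_2$.

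In both cases the two families cut out the same Cantor set on the line. Restrict to the parameters in $\mathcal C\cap[0,\nu^j]$, where $j$ is a large fixed integer. This set has thickness $24.5$ and is interleaved with itself.

By (F2), for $\Phi_Q$ there is a $C^1$ curve of tangencies between the two foliations in $D_3$, and it is $C^1$--close to the model line. On this curve, and on $S$, the two Cantor sets are close to those of the model and have thickness greater than $3$. So they are interleaved, and by (F3) their intersection contains a Cantor set. The leaves are $C^2$--close to those of the model. The remaining assertions follow from this and from Proposition \ref{Prop-realization}(2)--(3).
\end{proof}

From now on $\mathscr U$ is fixed so that Lemma \ref{Lemma-thick} holds.

\section{Saddles with large exponent}

\noindent{\sc Linked saddle:} A saddle $P$ of a table $Q\in\mathscr U$ is {\em linked} if $W^u(P)$ crosses a stable leaf of $\Lambda$ transversely, $W^s(P)$ crosses an unstable leaf transversely, and $P$ and these two heteroclinic orbits are regular and stay away from $J$.

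\begin{proposition}\label{Prop-exponent}
For every $Q\in\mathscr U$ and $\chi>0$, an arbitrarily small perturbation of $Q$ has a linked saddle $P$ with $\chi(P)>\chi$.
\end{proposition}

\begin{proof}
We identify a point of $D_5$ with the line of its next flight near $c_*$. On these lines we use the coordinates $(\vartheta,\xi)$, direction and depth.

\head{Step 1. The grazing reflection} Describe a line that crosses $I_*$ by a crossing point and its signed angle $\varphi$ with the wall there. The direction of the line is that of the wall plus $\varphi$. Since the curvature is non-zero, its depth is $\varphi^2$ times a positive smooth function. Reflection changes the sign of $\varphi$. So for small $\eta>0$ the reflection $\mathcal R$ has the form
$$
\mathcal R(\vartheta,\eta^2)=\big(\vartheta+\eta\,a(\vartheta,\eta),\ \eta^2+O(\eta^3)\big),
$$
where both coordinates are smooth in $(\vartheta,\eta)$ and $a\neq0$. Therefore
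\begin{equation}\label{eq-shear}
d\mathcal R=\frac a{2\eta}\,\partial_\vartheta\otimes d\xi+O(1).
\end{equation}
The inverse $\mathcal R^{-1}$ has the same form, with $a$ of the opposite sign.

\head{Step 2. A virtual periodic orbit} Choose a point $\zeta\in S$ as in Lemma \ref{Lemma-thick}(2), such that each of its two leaves is accumulated on both sides by other leaves. This excludes only countably many points. Take a small rectangle $R$ around $\zeta$, in coordinates where the unstable leaf is the horizontal axis and the stable leaf is the vertical axis. The curve $S$ is transverse to both directions in $R$.

The virtual orbit of $\zeta$ is a transverse homoclinic orbit of $\Lambda$. For $n$ large and $\iota\in\{0,1\}$, consider the branch $F$ of the virtual return map to $R$ with the following itinerary in $D_0\cup D_1$: the first $n$ symbols of the future of $\zeta$, then $\iota$, then the last $n$ symbols of the past of $\zeta$. By the inclination lemma:
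\begin{enumerate}[$\circ$]
\item $F$ maps a thin vertical strip of $R$ onto a thin horizontal strip. The strips converge to the axes as $n\to\infty$.
\item $dF$ sends vectors at a definite angle from the vertical to nearly horizontal vectors, and expands them by a factor that tends to infinity. The symmetric statement holds for $F^{-1}$.
\end{enumerate}
So $F$ has a hyperbolic fixed point $\zeta_n$, and $\zeta_n\to\zeta$.

Since $\partial_\vartheta$ is tangent to $S$, the function $b=d\xi(dF\,\partial_\vartheta)$ does not vanish on the strip. Changing $\iota$ changes its sign, because exactly one branch of the horseshoe reverses the horizontal orientation. We choose $\iota$ so that $ab>0$.

\head{Step 3. The saddle} Translate the central part of $I_*$ by $\mu$ in the normal direction, with a smooth cutoff. This changes neither $F$ nor the leaves. It changes the depth to a function $\xi_\mu$ with $\partial_\mu\xi_\mu\neq0$, and the reflection to $\mathcal R_\mu$. There are $\mu_n\to0$ with $\xi_{\mu_n}(\zeta_n)=0$.

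Let $L=L(\vartheta,\eta,\mu)$ be the line with direction $\vartheta$ and depth $\xi_\mu=\eta^2$. The equation $F\mathcal R_\mu(L)=L$ is smooth in $(\vartheta,\eta,\mu)$. At $\eta=0$ it reduces to $F(L)=L$, which is solved by $\zeta_n$ and $\mu_n$. At this solution $dF-{\rm Id}$ is invertible, and $(\vartheta,\mu)\mapsto L$ is a local diffeomorphism. So for each small $\eta>0$ there is a solution $(\vartheta,\mu)$, with $\mu\to\mu_n$ as $\eta\to0$.

This solution is a regular periodic orbit $P$ of the perturbed table, and its period does not depend on $\eta$. Fix $n$ and let $\eta\to0$. By \eqref{eq-shear}, its derivative over one period is
$$
\frac a{2\eta}\,(dF\,\partial_\vartheta)\otimes d\xi+O(1).
$$
The determinant is $1$ and the trace is $ab/(2\eta)+O(1)$, which tends to $+\infty$. Hence $P$ is a saddle and $\chi(P)\to\infty$. Its unstable direction at $L$ tends to that of $dF\,\partial_\vartheta$, so it is nearly horizontal.

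\head{Step 4. The saddle is linked} We drop the index $\mu$. Call a curve {\em rising} if it starts at $L$, is nearly horizontal, and its depth increases along it without exceeding $\xi_0$. We choose $\xi_0>0$ small and independent of $n$ and $\eta$, so that rising curves and their images under $\mathcal R$ lie well inside $R$. By \eqref{eq-shear}, we may also assume that $\mathcal R$ expands each rising curve and maps it to a curve whose direction is close to that of $a\,\partial_\vartheta$.

Let $\Gamma$ be rising. The curve $\mathcal R(\Gamma)$ starts in the domain of $F$. Apply $F$ to its initial portion in that strip. The image starts at $L$ and is nearly horizontal. Since $ab>0$, the depth increases along it. Either the image is at least twice as long as $\Gamma$, or it reaches a vertical side of $R$, and then its depth exceeds $\xi_0$.

Start with a short rising branch of $W^u(P)$ and iterate. We obtain a rising curve $\Gamma\subset W^u(P)$ that reaches depth $\xi_0$. The curve $\mathcal R(\Gamma)$ is nearly parallel to $S$, and its length is at least a constant times $\sqrt{\xi_0}$. Its initial point tends to $\zeta$ when $n\to\infty$ and $\eta\to0$. Stable leaves accumulate on both sides of the leaf of $\zeta$, so for $n$ large and $\eta$ small $\mathcal R(\Gamma)$ crosses one of them transversely.

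The future of the crossing point remains in $D_0\cup D_1$. Its past follows the branch $F$, with reflections in $I_*$ at positive depth. So this orbit is regular and never visits $D_3$. By Proposition \ref{Prop-realization}(2) it stays away from $J$, and so does $P$.

For $W^s(P)$ we use $\mathcal R^{-1}$ and $F^{-1}$. Since $\det dF>0$, the function $d\xi(dF^{-1}\partial_\vartheta)$ has the sign of $-b$. The sign condition becomes $(-a)(-b)>0$, so the same argument applies.
\end{proof}

\section{Infinite entropy}

Perturbations supported in $J$ affect neither $\Lambda$, nor a linked saddle, nor its two heteroclinic orbits.

\begin{lemma}\label{Lemma-supply}
Let $Q\in\mathscr U$ have a linked saddle $P$, and let $Z\subset J$ be finite. An arbitrarily small perturbation, supported in a compact subset of $J\setminus Z$, creates a quadratic private tangency of $P$. Its base point lies in $J\setminus Z$, and its orbit hits $J$ only there.
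\end{lemma}

\begin{proof}
By Lemma \ref{Lemma-thick}(1), an unstable leaf and a stable leaf of $\Lambda$ have a quadratic tangency over a point $s_0\in J\setminus Z$. Since $P$ is linked, the inclination lemma gives arcs of $W^u(P)$ that converge in $C^\infty$ to the first leaf, and whose pasts avoid $J$. Likewise there are arcs of $W^s(P)$ that converge to the second leaf, and whose futures avoid $J$.

Over a fixed small arc around $s_0$, these arcs are graphs $\gamma^u$ and $\gamma^s$. The function $\gamma^u-\gamma^s$ has a non-degenerate critical point near $s_0$, and its critical value $\mu$ is as small as we wish. Apply the mirror lemma to $\gamma^u$ with $G=-\mu G_0$, where $G_0$ is fixed and $G_0'=1$ near $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-main}]
Fix $Q\in\mathscr U$, $H>0$ and $r\geq2$. It is enough to find a table in $\mathscr B$, arbitrarily $C^r$--close to $Q$, that has an $H$--horseshoe together with all its neighbors. We make finitely many perturbations, each arbitrarily $C^r$--small.

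By Proposition \ref{Prop-exponent}, we may assume that $Q$ has a linked saddle $P$ with $\chi(P)>(r+1)H$. By Lemma \ref{Lemma-supply}, we may assume that $P$ has a private tangency with base point in $J$.

Suppose that $P$ has a private tangency $z_1$ of order $\geq n$ with base point in $J$. Its orbit is asymptotic to $P$, so it hits $J$ in a finite set $Z$. Lemma \ref{Lemma-supply} creates a quadratic private tangency $z_2$ without changing the orbit of $z_1$, and the pair satisfies the hypothesis of Lemma \ref{Lemma-merge}. That lemma gives a private tangency of order $\geq n+1$ with base point in $J$. These perturbations are $C^\infty$--small and supported in $J$, so the table remains in $\mathscr U$ and $P$ remains linked. By induction we obtain a private tangency of order $\geq r$.

Put its base point at $s=0$, so that $g(s)=O(s^{r+1})$. Let $\psi$ be a bump function equal to $1$ near $0$, and apply the mirror lemma with
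$$
G(s)=-\psi(s/\delta)\int_0^sg.
$$
Then $\|G\|_{r+1}=O(\delta)$ as $\delta\to0$, so the perturbation is $C^r$--small. Since $g+G'=0$ near $0$, the tangency is now flat. Lemma \ref{Lemma-snake} gives a last $C^r$--small perturbation with the required horseshoe.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-billiard} and Corollary \ref{Cor}]
Let $\mathscr U$ be the union of the open sets given by Theorem \ref{Thm-main}. Appendix A shows that it has properties (1) and (2). By Baire's theorem, a generic table in $\mathscr U$ has an $H$--horseshoe for every $H$.

The orbit of an $H$--horseshoe is a compact regular invariant set of entropy greater than $H$. By Abramov's formula, its suspension in the billiard flow has entropy greater than $H/{\rm diam}(Q)$. This proves Theorem \ref{Thm-billiard}. Part (2) of the corollary follows from the definition of an $H$--horseshoe.

Choose ergodic measures $\mu_j$ on these compact sets, with finite entropies at least $2^j$. The measure $\sum_{j\geq1}2^{-j}\mu_j$ has infinite entropy and is not ergodic. By Appendix B, adapted measures have finite entropy. This proves part (1).
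\end{proof}

\section{Convex tables with no measure of maximal entropy}

Let $\partial Q$ be a convex $C^r$ curve of positive curvature, with $r\geq3$. Gluing the two boundary circles of $M$ gives the torus $\partial Q\times\R\mathbb P^1$. The map $\partial Q\times\partial Q\to\partial Q\times\R\mathbb P^1$ that sends two points to the first point and the line through both is a $C^{r-1}$ diffeomorphism. Exchanging the two points and then reflecting the line gives $f$. So $f$ extends to a $C^{r-1}$ diffeomorphism of the torus, which fixes the glued circle pointwise and depends continuously on the wall.

For a diffeomorphism $f$ of a closed surface, let $\Per_n^\delta(f)$ be the set of fixed points of $f^n$ with one exponent $\geq\delta$ and the other $\leq-\delta$. This set is compact and consists of non-degenerate fixed points. So it is finite, and its cardinality is upper semicontinuous in the $C^1$ topology. We use three known results.
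\begin{enumerate}
\item[(F4)] $\htop$ is lower semicontinuous on $C^2$ diffeomorphisms \cite{Kat}, and continuous on $C^\infty$ diffeomorphisms \cite{Yom,New89}.
\item[(F5)] If $f$ is $C^\infty$ and $0<\delta<\htop(f)$, then $\limsup_n\frac1n\log\#\Per_n^\delta(f)=\htop(f)$ \cite[Main Theorem]{Bur}.
\item[(F6)] If $f$ is $C^2$, has a measure of maximal entropy, and $0<\delta<\htop(f)$, then there are $c>0$ and $q\geq1$ such that $\#\Per_n^\delta(f)\geq ce^{n\htop(f)}$ for all large multiples $n$ of $q$. This is due to Sarig \cite{Sar}; see \cite[Section 3 and Appendix A]{Bur} for this form.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Thm-no-MME}]
Put $\delta=H/4$. Let $Q_0$ be an ellipse whose major axis orbit $P$ has $\chi(P)>(r+1)H$; see Appendix A. It is integrable, so $\htop(Q_0)=0$. Take a flat private tangency of $P$, and an arc $I$ so small that the homoclinic orbits through the common graph over $I$ hit $I$ only once. Choose disjoint closed arcs $I_1,I_2,\ldots\subset I$.

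We construct $C^\infty$ tables $Q_j$ and nested closed $C^r$ balls $\mathscr V_j$ centered at $Q_j$, with radii tending to zero and consisting of tables of positive curvature. We require that $Q_j$ differ from $Q_{j-1}$ only in $I_j$, and that $\htop(Q_j)<H$. We also require that, for some multiple $n_j\geq j$ of $j!$, every table in $\mathscr V_j$ satisfy
\begin{equation}\label{eq-ball}
\htop>(1-2^{-j})H,\qquad\#\Per_{n_j}^\delta<\tfrac1je^{n_jH}.
\end{equation}

Let $\mathscr V_0$ be a small ball, and suppose that $Q_{j-1}$ and $\mathscr V_{j-1}$ are given. The earlier perturbations do not affect the homoclinic orbits over $I_j$, so $P$ still has a flat private tangency there. By Lemma \ref{Lemma-snake}, there is $G$ supported in $I_j$ such that $Q_{j-1}^G$ has entropy greater than $H$, and such that the path $Q_{j-1}^{tG}$, $0\leq t\leq1$, lies in the interior of $\mathscr V_{j-1}$.

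This path is continuous in $C^\infty$. By (F4) it contains a table $Q_j$ with $(1-2^{-j})H<\htop(Q_j)<H$. By (F5) we can choose $n_j$ so that $Q_j$ satisfies \eqref{eq-ball}. Both inequalities persist on a small ball $\mathscr V_j\subset\mathscr V_{j-1}$, by the two semicontinuity properties.

The tables $Q_j$ converge in $C^r$ to a table $Q_\infty$, which satisfies \eqref{eq-ball} for all $j$. So $\htop(Q_\infty)\geq H$. By lower semicontinuity, $\htop(Q_\infty)\leq\liminf\htop(Q_j)\leq H$. If $Q_\infty$ had a measure of maximal entropy, then (F6) would give $\#\Per_{n_j}^\delta\geq ce^{n_jH}$ for all large $j$. This contradicts \eqref{eq-ball}.
\end{proof}

\section*{Appendix A: Grazing connections in ellipses}

Let $E$ be an ellipse of eccentricity $e\in(0,1)$, and let $P$ be the orbit along its major axis. A chord through one focus is reflected into a chord through the other focus; we call such trajectories {\em focal}. It is classical that $P$ is a saddle with $\chi(P)=\log\frac{1+e}{1-e}$, and that the focal trajectories form both $W^u(P)$ and $W^s(P)$; see \cite[Chapter 4]{Tab}.

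A focal trajectory other than $P$ hits the upper and lower halves of the ellipse alternately. On each half its base points move monotonically from one vertex to the other, so they are all distinct. The lines through a focus form a graph over the wall. Hence every collision of such a trajectory is a flat private tangency.

\head{One obstacle} Up to time reversal, the focal trajectories other than $P$ form a circle. At least one and at most two of them pass through a given interior point off the major axis. So a small obstacle $O$ around that point meets some of them but not all, and it misses $P$. The trajectories that meet $O$ form a closed set. A boundary element $\mathcal O$ of this set touches $O$ at finitely many points, always tangentially.

Shrink $O$ slightly near all of these points except one, $c_*$. Then (GC1) and (GC2) hold. To first order, the focal lines turn about a focus, while the tangent lines turn about $c_*$. This gives (GC3). So $E\setminus O$ is a limit of tables with a grazing connection, which proves Theorem \ref{Thm-billiard}(2).

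\head{No obstacle} Fix a focal trajectory $\mathcal O\neq P$. Take a component of $E\setminus(\mathcal O\cup P)$ adjacent to an arc of the ellipse. Remove from it a thin smooth finger, attached to that arc, whose round tip touches one chord of $\mathcal O$ at a point that lies on no other chord. The resulting table is simply connected, and $\mathcal O$ is a grazing connection for the same reasons. This proves Theorem \ref{Thm-billiard}(1).

\section*{Appendix B: Adapted measures have finite entropy}

This is a crude form of the Ruelle inequality; compare \cite{KS}. We use the position and angle coordinates $(s,\theta)$ on $M$. In them $\|df_x\|\leq C/\cos\theta(f(x))$, by the formula for $df$ in \cite[Chapter 2]{CM}.

Put $\varrho(x)=\min\{1,d(x,\mathscr D),d(f(x),\mathscr D)\}$. Since $\partial M\subset\mathscr D$, we have $\cos\theta(f(x))\geq c\varrho(x)$. By a continuity argument, after changing the constants, $f$ is $C\varrho(x)^{-1}$--Lipschitz on the ball of radius $c\varrho(x)^2$ around $x$.

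Let $\mu$ be adapted. Then $j(x)=\lfloor-\log_2\varrho(x)\rfloor$ is integrable, so the partition into the level sets of $j$ has finite entropy $H_0$. Define a partition $\mathscr P_k$ by cutting the level set of value $j$ along a dyadic grid of side $c'4^{-j}2^{-k}$, with $c'$ small. These partitions have finite entropy, and they increase to the partition into points.

The image of an atom of $\mathscr P_k$ has diameter at most $C2^{-k}$. So it meets at most $C16^{j}$ atoms of $\mathscr P_k$ in the level set of value $j$. Therefore
$$
h_\mu(f,\mathscr P_k)\leq H_\mu(f^{-1}\mathscr P_k\mid\mathscr P_k)\leq H_0+\log C+\log16\int j\,d\mu.
$$
The bound does not depend on $k$, so $h_\mu(f)<\infty$.

\end{document}
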